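# Parahoric induction on loop Lie algebras, and the limits of affine Springer theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bouthier, Kazhdan and Varshavsky proved that the affine Grothendieck–Springer sheaf is a perverse intermediate extension, and computed its endomorphisms. We extend their theorem from one sheaf to a functor. Induction from any parahoric subgroup is $t$-exact on all constructible complexes, and every induced perverse sheaf is an intermediate extension from one explicit open substack. We also determine the derived endomorphism algebras of the affine Grothendieck–Springer and Springer sheaves. Finally, we show that perversity fails at positive depth, which disproves a conjecture of Ngô and Yun.

## Introduction

### 0.1. Motivation and main results

**0.1.1. The finite-dimensional case.** Fix an algebraically closed field $k$ and a prime $\ell\ne\operatorname{char}k$. Let $G$ be a connected reductive group with maximal torus $T$, rank $r$, root system $R$ and Weyl group $W$. Gothic letters denote Lie algebras.

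The Grothendieck–Springer sheaf on $[\mathfrak g/G]$ is induced from the constant sheaf on $[\mathfrak t/T]$. Its perversity is one instance of the $t$-exactness of parabolic induction (see [Lu], [BY]).

**0.1.2. The affine case.** Put $\mathcal X=[\mathcal L\mathfrak g/\mathcal LG]$, and let $\widetilde W$ be the extended affine Weyl group. Let $\mathfrak D\in k[\mathfrak g]^G$ be the discriminant, which is homogeneous of degree $|R|$. Write $\mathcal X_{\le m}$ for the open substack $\operatorname{val}\mathfrak D\le m$, and put $\mathcal X_\bullet=\bigcup_m\mathcal X_{\le m}$.

When $|W|$ is invertible in $k$, the paper [BKV] constructs a perverse $t$-structure on $\mathcal D(\mathcal X_\bullet)$. Its main result, Theorem 7.1.4, concerns the restriction $\mathcal S_\bullet$ of the affine Grothendieck–Springer sheaf $\mathcal S$. It says that $\mathcal S_\bullet$ is perverse, is the intermediate extension from $\mathcal X_{\le0}$, and has endomorphism algebra $\overline{\mathbb Q}_\ell[\widetilde W]$.

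**0.1.3. Parahoric induction.** For a parahoric subgroup $P$ with reductive quotient $L$, consider
$$[\mathfrak l/L]\xleftarrow{\ q\ }[\mathfrak p/P]\xrightarrow{\ p\ }\mathcal X,\qquad \operatorname{Ind}_P=p_!q^!:\mathcal D_c([\mathfrak l/L])\to\mathcal D(\mathcal X).$$
The stack $[\mathfrak l/L]$ has dimension zero, and we give it the usual perverse $t$-structure. For the Iwahori subgroup $I$ we have $\mathcal S=\operatorname{Ind}_I(\omega)$. Up to a shift, the affine Springer sheaf is $\mathcal S_{\rm tn}=\operatorname{Ind}_I(\delta_0)$, where $\delta_0$ is the perverse skyscraper at $0$.

**0.1.4. Main results.** In §2 we define a $t$-structure on $\mathcal D(\mathcal X)$ in every characteristic. When $|W|$ is invertible, restriction to $\mathcal X_\bullet$ is $t$-exact for the $t$-structure of [BKV].

**Theorem A.** *(a) The functor $\operatorname{Ind}_P$ is $t$-exact for every parahoric $P$.*

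*Assume that $\mathfrak t$ contains a regular semisimple element, as it does when $|W|$ is invertible.*

*(b) For every perverse $A$, both $\operatorname{Ind}_P(A)$ and its restriction to $\mathcal X_\bullet$ are intermediate extensions from $\mathcal X_{\le|R|}$. The bound $|R|$ cannot be lowered.*

*(c) Restriction to $\mathcal X_\bullet$ induces an isomorphism on $\operatorname{RHom}(\operatorname{Ind}_{P'}A',\operatorname{Ind}_PA)$ for all $P,P',A,A'$.*

Let $\mathbb H=\overline{\mathbb Q}_\ell[\widetilde W]\ltimes H^*(BT)$, regarded as a dg algebra with zero differential.

**Theorem B.** *Assume that $|W|$ is invertible in $k$. Restriction identifies the derived endomorphism algebras of $\mathcal S$, $\mathcal S_\bullet$, $\mathcal S_{\rm tn}$ and $\mathcal S_{{\rm tn},\bullet}$, and they are quasi-isomorphic to $\mathbb H$. Hence each of these sheaves generates a thick subcategory equivalent to $\operatorname{Perf}(\mathbb H)$.*

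**0.1.5. Positive depth.** The sheaves in Theorem A have depth zero. Ngô and Yun proposed character sheaves of arbitrary depth, and conjectured that they are perverse in the sense of [BKV] (see [NY, §3.7]). They single out the epipelagic sheaves [NY, (3.21)] as the next open case, and report having verified it for $\mathrm{SL}_2$.

The epipelagic sheaf for the Coxeter torus is the *simple supercuspidal sheaf* $\mathcal F$. It is the direct image of an affine generic Artin–Schreier sheaf on $[\mathfrak i^+/I^+]$, where $I^+$ is the pro-unipotent radical of $I$. We use only this description, made precise in 4.1.1.

**Theorem C.** *Let $G$ be adjoint of type $E_6$ over $\overline{\mathbb F}_p$, with $p$ sufficiently large. Then no shift of $\mathcal F|_{\mathcal X_\bullet}$ is perverse for the $t$-structure of* [BKV].

We do not determine which sheaves of positive depth are perverse.

**0.1.6. Relation to earlier work.**

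(a) The theorem of [BKV] has been extended to loop groups and coinvariants in [BKV2], and to mixed characteristic in [NV]. He, Heleodoro and Zhu [HHZ] study parahoric induction of character sheaves on loop groups. They obtain a block decomposition and a $t$-structure on the category these sheaves generate. Theorem A concerns arbitrary constructible sheaves and the geometric $t$-structure.

(b) The proof of Lemma 1.2.1 adapts Lusztig's argument [Lu, Proposition 1.2]. The computation of Ext groups through a Steinberg variety goes back to Ginzburg [CG]. Affine Steinberg varieties are related to double affine Hecke algebras in [Va] and [GKO]. The finite-dimensional models for Theorem B are [BM] and [Ri], and its proof uses the degree zero computation of [BKV].

(c) The example in Theorem C was suggested by the behaviour of exterior powers in Springer theory [So], and by the description of homogeneous affine Springer fibers in [OY].

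### 0.2. Outline of proofs and plan of the paper

Part 1 develops the tools. In Section 1 we attach to a subscheme $Z\subset\mathcal L\mathfrak g$ the dimension $\sigma(Z)$ of its Steinberg stack, and prove a Cauchy–Schwarz inequality for these dimensions. In Section 2 we use $\sigma$ to define the $t$-structure, and compare it with that of [BKV].

Part 2 contains the applications. Theorems A and B are proved in Section 3. In Section 4 we express a direct summand of a fiber of $\mathcal F$ through Ext groups over $\mathbb H$. We then exhibit a class in a degree which perversity forbids.

We use the sheaf formalism of [BKV, §5], which requires no assumption on the characteristic. Tate twists are ignored.

# Part 1. Dimension estimates and the perverse $t$-structure

## 1. Dimension estimates

### 1.1. Cylinders

**1.1.1. Notation.** We write $gx$ for the adjoint action, and identify elements $w\in\widetilde W$ with representatives in $\mathcal LG$. The length of $w$ is $l(w)$. The letter $P$ denotes a parahoric containing $I$.

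A *cylinder* is a subscheme $Z\subset t^{-n}\mathfrak i$ which is the preimage of a locally closed subvariety $Z_m\subset t^{-n}\mathfrak i/t^m\mathfrak i$. Put
$$\dim Z=\dim Z_m-m\dim G.$$
Thus $\dim\mathfrak i=0$. Since $\det\operatorname{Ad}=1$, the group $\mathcal LG(k)$ preserves dimensions of cylinders.

**1.1.2. Steinberg dimension.** For $I$-stable cylinders $Z,Z'$, put
$$C_w(Z,Z')=\{(x,gI)\in Z\times IwI/I\mid g^{-1}x\in Z'\}.$$
This scheme also comes from a finite level. With the same normalization, its dimension is $\dim(Z\cap wZ')+l(w)$. Define
$$\sigma(Z,Z')=\sup_w\dim C_w(Z,Z'),\qquad \sigma(Z)=\sigma(Z,Z).$$
This function is monotone in each argument. It never equals $+\infty$, because $\dim(\mathfrak i\cap w\mathfrak i)=-l(w)$.

**Lemma 1.1.3.** *We have $2\sigma(Z,Z')\le\sigma(Z)+\sigma(Z')$.*

*Proof.* For a geometric point $x$, put $\phi_Z(x)=\dim\{gI\mid g^{-1}x\in Z\}$. This depends only on the $\mathcal LG$-orbit of $x$. If $Y\subset Z$ is an irreducible cylinder with generic point $y$, then
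$$\dim Y+\phi_Z(y)\le\sigma(Z).$$

Let $D$ be an irreducible component of $Z\cap wZ'$. Let $Y\subset Z$ and $Y'\subset Z'$ be the closures of $ID$ and $Iw^{-1}D$, with generic points $y$ and $y'$. The $I$-saturation of $D\times\{wI\}$ in $C_w(Z,Z')$ dominates $Y$. Hence
$$\dim D+l(w)\le\dim Y+\phi_{Z'}(y).$$
The same argument, applied to $w^{-1}D\subset Z'\cap w^{-1}Z$, gives
$$\dim D+l(w)\le\dim Y'+\phi_Z(y').$$
Over a field extension, both $y$ and $y'$ are conjugate to the generic point of $D$. We may therefore interchange them as arguments of $\phi$. Adding the two inequalities proves the lemma. ∎

### 1.2. Parahoric subalgebras

The dimension of a point of an Artin stack means the dimension of its closure.

**Lemma 1.2.1.** *(a) Let $Q$ be a parabolic subgroup of a reductive group $L$, with reductive quotient $M$. If $y\in[\mathfrak q/Q]$ has images $x\in[\mathfrak l/L]$ and $u\in[\mathfrak m/M]$, then $2\dim y\le\dim x+\dim u$.*

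*(b) Let $(Q_1,Q_2)$ be a pair of parabolic subgroups of a reductive group, or a pair $(P,wPw^{-1})$. Let $M_i$ be the reductive quotients, and let $S_i\subset\mathfrak m_i$ be invariant subvarieties of codimensions $c_i$. Then the preimage of $S_1\times S_2$ in $\mathfrak q_1\cap\mathfrak q_2$ has codimension at least $(c_1+c_2)/2$.*

*Proof.* We first deduce (b) from (a) for the groups $M_i$. By the root space decomposition, $\mathfrak q_1\cap\mathfrak q_2$ maps onto $\mathfrak q_1'\times_{\mathfrak m'}\mathfrak q_2'$, where $Q_i'\subset M_i$ are parabolics with a common reductive quotient $M'$. So we may compute the codimension in the zero-dimensional stack
$$[\mathfrak q'_1/Q'_1]\times_{[\mathfrak m'/M']}[\mathfrak q'_2/Q'_2].$$
A point lying over $(y_1,u',y_2)$ has dimension at most $\dim y_1+\dim y_2-\dim u'$. If $y_i$ maps to $[S_i/M_i]$, then (a) bounds this number by $-(c_1+c_2)/2$.

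We prove (a) by induction on $\dim L$. The case $Q=L$ is trivial. Otherwise let $\mathcal Y$ be the closure of $y$. Then $\mathcal Y\times_{[\mathfrak l/L]}\mathcal Y$ has dimension at least $2\dim y-\dim x$.

The Bruhat decomposition cuts this fiber product into substacks of the zero-dimensional stacks $[(\mathfrak q\cap w\mathfrak q)/(Q\cap wQw^{-1})]$. By induction, (b) applies to them, with $S_i$ given by the closure of $u$. Hence each piece has dimension at most $\dim u$. ∎

**1.2.2. Notation.** Put $n_P=\dim P/I=\dim\mathfrak p$. For an irreducible invariant subvariety $S\subset\mathfrak l$ of codimension $c$, let $Y_S\subset\mathfrak p$ be its preimage. Then $\dim Y_S=n_P-c$. Put $Y_S^{(0)}=Y_S$, and for $j\ge1$ let $Y_S^{(j)}\subset Y_S$ be the locus $\operatorname{val}\mathfrak D>j|R|$.

**Proposition 1.2.3.** *We have $\sigma(Y_S)\le2n_P-c$. If $\mathfrak t$ contains a regular semisimple element $h$, then $\sigma(Y_S^{(j)})\le2n_P-c-j$ for all $j\geq 0$.*

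*Proof.* The quotient $(\mathfrak p\cap w\mathfrak p)/(\mathfrak i\cap w\mathfrak i)$ embeds in $\mathfrak p/\mathfrak i\oplus w\mathfrak p/w\mathfrak i$. Thus $\dim(\mathfrak p\cap w\mathfrak p)+l(w)\le2n_P$, and Lemma 1.2.1(b) gives the first assertion.

The cylinder $Y_S\cap wY_S$ is stable under translation by $tk[[t]]h$. For fixed $x$, the polynomial $u\mapsto\mathfrak D(x+uh)$ has degree $|R|$ and leading coefficient $\mathfrak D(h)\in k^\times$. If its value at $u$ has valuation greater than $j|R|$, then $\operatorname{val}(u-u_0)>j$ for one of its roots $u_0$.

This leaves finitely many possibilities for $u$ in the $j$-dimensional space $tk[[t]]/(t^{j+1})$. So the condition on $\mathfrak D$ lowers the dimension of $Y_S\cap wY_S$ by at least $j$, for every $w$. ∎

## 2. The perverse $t$-structure

### 2.1. Sheaves on cylinders

**2.1.1. The standard $t$-structure.** For a cylinder $Z$ we have $\mathcal D(Z)=\operatorname{Ind}(\operatorname{colim}_m\mathcal D_c(Z_m))$. The transition functors are $!$-pullbacks along affine space bundles, so they are fully faithful.

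Define a $t$-structure $(\mathcal D^{\le0}(Z),\mathcal D^{\ge0}(Z))$ as follows. The pullback of $A\in\mathcal D_c(Z_m)$ has the standard cohomological degrees of $A[-2m\dim G]$, and we extend by filtered colimits. If $Z$ is smooth of pure dimension, then $\omega_Z$ lies in degree $-2\dim Z$. For an embedding $i$ of cylinders, $i_!$ and $i^*$ are exact, while $i_*$ and $i^!$ are left exact.

Local systems and equivariant constructible complexes will always come from a finite level. Operations on them are computed at that level, using [BKV, 5.2.7, 5.3.9, 5.4.5].

**2.1.2. Descent.** Let $Z$ be $I$-stable, and let $A,B\in\mathcal D([Z/I])$ with $A$ constructible. The group $I^+$ is acyclic. Therefore $\operatorname{RHom}_{[Z/I]}(A,B)$ is a totalization with terms $R\Gamma(T^n)\otimes\operatorname{RHom}_Z(A,B)$.

It follows that any lower bound on the degrees of $\operatorname{RHom}_Z(A,B)$ holds equivariantly as well. Moreover, $\operatorname{RHom}_{[Z/I]}(A,-)$ commutes with filtered colimits along which such a bound is uniform.

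**2.1.3. Averaging.** For $\Lambda=t^{-n}\mathfrak i$, the map $p:[\Lambda/I]\to\mathcal X$ is ind-fp-proper, because $\mathcal LG/I$ is ind-projective. Put $\operatorname{Av}=p_!$. This functor satisfies base change for $!$-pullbacks, and for $*$-pullbacks to fp-closed substacks [BKV, 5.3.7, 5.5.4, 5.5.7].

Let $f_Z:Z\to\mathcal X$ be the projection from an $I$-stable cylinder. Filter $\mathcal LG/I$ by finite closed unions of Schubert cells. This gives an exhaustive equivariant filtration of $f_Z^!\operatorname{Av}(B)$ with graded pieces
$$c_{w*}d_w^!B,\qquad Z\xleftarrow{\ c_w\ }C_w(Z,\Lambda)\xrightarrow{\ d_w\ }[\Lambda/I], \tag{2.1}$$
where $c_w(x,gI)=x$ and $d_w(x,gI)=g^{-1}x$.

**2.1.4. The functor $f_{Z!}$.** The functor $f_Z^!$ has a left adjoint. It suffices to construct it on a constructible complex $A$. Such an $A$ descends to $[Z/K]$ for a small congruence subgroup $K\subset I$, and pullback from $[Z/K]$ to $Z$ is fully faithful. The map $[Z/K]\to[\Lambda/I]$ is fp-representable with placid target, so its $!$-pullback has a left adjoint [BKV, 5.3.9]. Now compose with $\operatorname{Av}$.

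### 2.2. Construction and basic estimates

**Definition 2.2.1.** Let $\mathcal U$ be $\mathcal X$, $\mathcal X_\bullet$ or $\mathcal X_{\le m}$. An object $K\in\mathcal D(\mathcal U)$ lies in ${}^p\mathcal D^{\ge0}(\mathcal U)$ if
$$f_Z^!K\in\mathcal D^{\ge-\sigma(Z)}(Z) \tag{2.2}$$
for every nonempty $I$-stable cylinder $Z$ lying over $\mathcal U$.

By [HA, 1.4.4.11] this defines a $t$-structure. Its nonpositive part is generated, under colimits and extensions, by the objects $f_{Z!}A[\sigma(Z)]$ with $A\in\mathcal D_c^{\le0}(Z)$.

**2.2.2. Locality.**

(a) Since $\sigma$ is monotone, (2.2) holds for $Z$ if it holds for the members of a finite partition of $Z$ into $I$-stable cylinders.

(b) Restriction from $\mathcal X$ to $\mathcal X_{\le m}$ or to $\mathcal X_\bullet$ is $t$-exact. Left exactness is clear. For the embedding $j_m$ of $\mathcal X_{\le m}$, the functor $j_{m*}$ commutes with $!$-pullbacks, so it is left exact by monotonicity of $\sigma$. The right adjoint $K\mapsto\lim_mj_{m*}(K|_{\mathcal X_{\le m}})$ of restriction to $\mathcal X_\bullet$ is then left exact as well.

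**Proposition 2.2.3.** *Let $i:Y\to\Lambda$ be an $I$-stable cylinder.*

*(a) If $A$ is an equivariant constructible complex in $\mathcal D^{\le0}(Y)$, then $\operatorname{Av}(i_!A)\in{}^p\mathcal D^{\le\sigma(Y)}$.*

*(b) If $\mathcal V$ is an equivariant local system on $Y$, then $\operatorname{Av}(i_*(\mathcal V\otimes\omega_Y))\in{}^p\mathcal D^{\ge-\sigma(Y)}$.*

*Proof.* (a) If $K\in{}^p\mathcal D^{>\sigma(Y)}$, then $f_Y^!K\in\mathcal D^{>0}(Y)$. By 2.1.2, $\operatorname{Hom}(\operatorname{Av}(i_!A),K)=0$.

(b) The pieces (2.1) are direct images from $C_w(Z,Y)$ of the dualizing complex twisted by a local system. On a variety of dimension $d$, such a complex lies in degrees $\ge-2d$. So the pullback to $Z$ lies in $\mathcal D^{\ge-2\sigma(Z,Y)}(Z)$. Now apply Lemma 1.1.3. ∎

### 2.3. Comparison of $t$-structures

**2.3.1. Recollections.** Assume that $|W|$ is invertible. The $t$-structure of [BKV] is determined by the conditions
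$$\eta_\alpha^!K\in{}^a\mathcal D^{\ge-\nu_\alpha}(\mathcal X_\alpha).$$
Here $\eta_\alpha:\mathcal X_\alpha\to\mathcal X_\bullet$ runs over the root valuation strata, and ${}^a\mathcal D$ is the $!$-adapted perverse $t$-structure. Multiplication by $t$ permutes the strata and increases $\nu_\alpha$ by $\dim G$ [BKV, §7.2].

For a stratum of compact elements we use the following facts [BKV, 3.3.4, 3.4.9, 4.1.12, 4.3.4, 7.1.3].

- Its preimage $\mathfrak i_\alpha\subset\mathfrak i$ has pure codimension $b$.
- There is a smooth covering $\mathfrak t_\alpha\to\mathcal X_\alpha$. The scheme $\mathfrak t_\alpha$ is strongly pro-smooth, and is a finite Galois cover of the stratum $\mathfrak c_\alpha$ in the arc space of the Chevalley quotient.
- The pullback $X\to\mathfrak t_\alpha$ of $[\mathfrak i_\alpha/I]\to\mathcal X_\alpha$ is surjective, locally finitely presented, universally open and equidimensional of relative dimension $\delta$. It becomes fp-proper after dividing by a lattice.
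- We have $\nu_\alpha=b+\delta$.

**Proposition 2.3.2.** *On $\mathcal D(\mathcal X_\bullet)$, Definition 2.2.1 gives the $t$-structure of* [BKV].

*Proof.* Direct image under multiplication by $t$ carries the nonnegative part of either $t$-structure onto its part of degree $\ge\dim G$. By this and 2.2.2(a), it suffices to treat one stratum of compact elements and cylinders $Z\subset\mathfrak i_\alpha$. Put $\nu=\nu_\alpha$, and let $K\in\mathcal D(\mathcal X_\alpha)$.

**Step 1.** On a scheme of finite type, shift the standard $t$-structure by $2d$ on the locus of local dimension $d$, and glue. Denote the result by ${}^o\mathcal D$. Smooth $!$-pullbacks are exact for it, so the construction of [BKV, 6.3.1–6.3.3] extends it to placid stacks. On a cylinder of pure dimension, ${}^o\mathcal D^{\ge n}(Z)=\mathcal D^{\ge n-2\dim Z}(Z)$.

The category ${}^a\mathcal D^{\le0}(\mathfrak t_\alpha)$ is generated by the objects $i_!A[c]$. Here $i:C'\to\mathfrak t_\alpha$ is a smooth fp-locally closed subscheme of pure codimension $c$, and $A\in{}^o\mathcal D_c^{\le0}(C')$. Thus the condition of [BKV] reads
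$$K|^!_{C'}\in{}^o\mathcal D^{\ge-\nu-c}(C')\quad\text{for all such }C'. \tag{2.3}$$
It may be checked after partitioning $C'$.

**Step 2.** Let $X_Z\subset X$ be the preimage of $[Z/I]$. Call $Z$ *good* if the following conditions hold:

- $Z$ has pure dimension;
- $Z$ maps to a smooth fp-locally closed subscheme $C\subset\mathfrak c_\alpha$ of pure codimension $c$;
- $X_Z$ is equidimensional over the preimage $\widetilde C\subset\mathfrak t_\alpha$ of $C$.

By additivity of dimension functions, the relative dimension is then $\dim Z+b+\delta+c$. Therefore $\sigma(Z)=2\dim Z+\nu+c$. Both $Z$ and $X_Z$ are smooth coverings of $[Z/I]$. So for good $Z$, condition (2.2) reads
$$K|^!_{X_Z}\in{}^o\mathcal D^{\ge-\nu-c}(X_Z). \tag{2.4}$$

Every $Z$ has a finite partition into good cylinders. Indeed, the quotient of $X_Z$ by the lattice is finitely presented over $\mathfrak t_\alpha$. By generic flatness at a finite level, we can partition $\mathfrak c_\alpha$ so that $X_Z$ is flat over each $\widetilde C$. We then partition each resulting part of $Z$ according to local dimension.

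**Step 3.** The $!$-pullback along an equidimensional map between schemes of pure dimension is left exact for ${}^o\mathcal D$. Hence (2.3) implies (2.4), and so it implies (2.2) for all $Z$.

Conversely, assume (2.2). After partitioning at a finite level, we may suppose that $C'$ is a component of some $\widetilde C$. By generic smoothness, we may also suppose that there is a finite universal homeomorphism $C''\to C'$ such that an open subscheme of $(X\times_{\mathfrak t_\alpha}C'')_{\rm red}$ is a smooth covering of $C''$. Pullback to this subscheme is exact and conservative. The full preimage $Z\subset\mathfrak i_\alpha$ of $C$ is good, so (2.4) for this $Z$ implies (2.3). ∎

### 2.4. The Bruhat filtration

Let $Y\subset\mathcal L\mathfrak g$ be an $I$-stable lattice, and let $E$ be its quotient by a smaller $I$-stable lattice. For an equivariant constructible complex $A$ on $E$, let $\operatorname{Av}_Y(A)$ be the average of its $!$-pullback to $Y$.

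**Lemma 2.4.1.** *Given two such triples $(Y,E,A)$ and $(Y',E',A')$, let $E_w\subset E\times E'$ be the image of $Y\cap wY'$ under $x\mapsto(x,w^{-1}x)$. Then $\operatorname{RHom}(\operatorname{Av}_YA,\operatorname{Av}_{Y'}A')$ has an exhaustive filtration with graded pieces*
$$\operatorname{RHom}_{[E_w/T]}(\operatorname{pr}_1^*A,\operatorname{pr}_2^!A')[2n_w],\qquad w\in\widetilde W,$$
*where $n_w=\dim(Y\cap wY')+l(w)-\dim E_w-\dim Y+\dim E$.*

*Proof.* Use adjunction and the filtration (2.1). After stratifying $E'$, the proof of Proposition 2.2.3(b) bounds its pieces below, uniformly in $w$. By 2.1.2, $\operatorname{RHom}$ commutes with the colimit.

The term indexed by $w$ is computed on $[(Y\cap wY')/(I\cap wIw^{-1})]$. Replacing the group by $T$, and the vector space by $E_w$, only removes acyclic fibers. The shift arises from converting smooth $!$-pullbacks into $*$-pullbacks at a finite level. ∎

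# Part 2. Applications to affine Springer theory

## 3. The main theorems

### 3.1. Proof of Theorem A

Let $A$ be perverse on $[\mathfrak l/L]$, and put $K=\operatorname{Ind}_PA$. Let $\iota_0$ be the identity of $\mathcal X$. For $j\ge1$, let $\iota_j$ be the embedding of the complement of $\mathcal X_{\le j|R|}$. We claim that
$$\iota_{j*}\iota_j^*K\in{}^p\mathcal D^{\le-j},\qquad \iota_{j*}\iota_j^!K\in{}^p\mathcal D^{\ge j}, \tag{3.1}$$
where for $j\ge1$ we assume that $\mathfrak t$ contains a regular semisimple element $h$.

The map $[\mathfrak p/I]\to[\mathfrak p/P]$ is a flag bundle. Hence $K$ and $K[2n_P]$ are direct summands of $K'=\operatorname{Av}_{\mathfrak p}(A)$. Choose a stratification of $\mathfrak l$, adapted to $A$, by smooth connected invariant subvarieties $i_S:S\to\mathfrak l$. Write $c$ for the codimension of $S$.

The sheaf $A$ is an iterated extension of objects $i_{S!}(\mathcal V\otimes\omega)[c+m]$ with $m\ge0$. On $Y_S$, the pullback of such an object lies in standard degree $\le-(2n_P-c)$. So does its $*$-restriction to $Y_S^{(j)}$. Propositions 1.2.3 and 2.2.3(a) give $\iota_{j*}\iota_j^*K'\in{}^p\mathcal D^{\le-j}$.

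The sheaf $A$ is also an iterated extension of objects $i_{S*}(\mathcal V\otimes\omega)[c-m]$ with $m\ge0$. Propositions 1.2.3 and 2.2.3(b) give $\iota_{j*}\iota_j^!K'\in{}^p\mathcal D^{\ge j-2n_P}$. Passing to the summands $K$ and $K[2n_P]$ respectively proves (3.1).

(a) This is the case $j=0$.

(b) By the case $j=1$, the sheaf $K$ has no nonzero subobject or quotient supported outside $\mathcal X_{\le|R|}$. The same estimates hold after restriction to $\mathcal X_\bullet$. For optimality, the sheaf $\operatorname{Ind}_{\mathcal L^+G}(\delta_0)$ vanishes on $\mathcal X_{\le|R|-1}$ and has a nonzero fiber at $th$.

(c) We may assume that $A$ and $A'$ are perverse. The fiber of the restriction map on $\operatorname{RHom}$, from $\mathcal X$ to $\mathcal X_{\le j|R|}$, is $\operatorname{RHom}(\operatorname{Ind}_{P'}A',\iota_{j*}\iota_j^!K)$. It lies in degrees $\ge j$. Now take the limit over $j$. ∎

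### 3.2. Proof of Theorem B

By Theorem A(c) it suffices to work on $\mathcal X$, and [BKV, 7.1.4] gives $\operatorname{End}(\mathcal S)=\overline{\mathbb Q}_\ell[\widetilde W]$.

**Step 1: a basis.** The algebra $H^*(BT)=\operatorname{Ext}^*_{[\mathfrak i/I]}(\omega,\omega)$ maps to $\operatorname{Ext}^*(\mathcal S,\mathcal S)$. Apply Lemma 2.4.1 with $Y=Y'=\mathfrak i$ and $E=E'=0$. All $n_w$ vanish, and each graded piece is a free right $H^*(BT)$-module on one generator of degree zero. The connecting maps vanish by parity. So every element of $\operatorname{Ext}^*(\mathcal S,\mathcal S)$ is uniquely a finite sum $\sum w\,\xi_w$ with $\xi_w\in H^*(BT)$.

**Step 2: the relations.** A regular semisimple element $h\in\mathfrak t$ defines a map $BT\to\mathcal X$. The reduced affine Springer fiber at $h$ is $\widetilde W$. Hence $\operatorname{Ext}^*(\mathcal S,\mathcal S)$ acts $H^*(BT)$-linearly on $\bigoplus_{u\in\widetilde W}H^*(BT)[u]$. By [BKV, 4.2.4] and the definition of the action of $\xi$,
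$$w[u]=[uw^{-1}],\qquad \xi[u]=u(\xi)\,[u].$$
Applying $\sum w\xi_w$ to $[1]$ shows that this action is faithful. It satisfies $w\xi w^{-1}=w(\xi)$. Thus $\operatorname{Ext}^*(\mathcal S,\mathcal S)=\mathbb H$.

**Step 3: the Springer sheaf.** The $!$-restriction of $\mathcal S$ to the topologically nilpotent locus is $\mathcal S_{\rm tn}[-r]$. The induced map of derived endomorphism algebras respects the Bruhat filtrations.

Both $\mathfrak i$ and $\mathfrak i\cap w\mathfrak i$ are smooth over $\mathfrak t$, with zero fibers $\mathfrak i^+$ and $\mathfrak i^+\cap w\mathfrak i^+$. So on the piece indexed by $w$, our map is the restriction
$$H_T^*(\mathfrak i\cap w\mathfrak i)\to H_T^*(\mathfrak i^+\cap w\mathfrak i^+),$$
which is an isomorphism.

**Step 4: formality.** All the geometry is defined over the prime field. Choose an automorphism of $k$ whose $\ell$-adic cyclotomic character has infinite order. It induces an automorphism of $\operatorname{REnd}(\mathcal S)$ which fixes $\widetilde W$ and scales $H^2(BT)$ by a number $q$ of infinite order. So it acts on $\mathbb H^{2n}$ by $q^n$. A dg algebra over a field which admits such an automorphism is formal [DH]. ∎

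**3.2.1. Remark.** We have $\mathcal S=\operatorname{Ind}_P(\mathcal S_L)$, where $\mathcal S_L$ is the Grothendieck–Springer sheaf of $L$. The Weyl group of $L$, viewed inside $\widetilde W$, acts through its classical action on $\mathcal S_L$. An element of length zero acts through the automorphism of $[\mathfrak i/I]$ which it defines. Both assertions can be checked on $\mathcal X_{\le0}$, where all these actions are by deck transformations.

## 4. Failure of perversity at positive depth

In this section $G$ is simple and adjoint, and $k=\overline{\mathbb F}_p$ with $p$ large. Write $\widetilde W=W_a\rtimes\Omega$, where $W_a=Q^\vee\rtimes W$ is the affine Weyl group and $\Omega$ consists of the elements of length zero.

### 4.1. The simple supercuspidal sheaf

**4.1.1. Construction.** Let $\alpha_i$, $i\in\Delta$, be the simple affine roots. They satisfy $\sum n_i\alpha_i=1$ with $n_i>0$. Let $V$ be the quotient of $\mathfrak i^+$ formed by their root spaces, with coordinates $a_i$. For $J\subset\Delta$, let $V_J$ be the span of the corresponding axes. Write
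$$\Phi=\operatorname{Av}_{\mathfrak i^+}:\mathcal D_c([V/T])\to\mathcal D(\mathcal X),$$
so that $\mathcal S_{\rm tn}=\Phi(\omega)[r]$.

Let $\pi:V\to[V/T]$ be the projection, and let $\mathrm{AS}$ be the Artin–Schreier sheaf of $\sum a_i$. Put
$$\mathrm{Kl}=\pi_!(\mathrm{AS}\otimes\omega_V),\qquad\mathcal F=\Phi(\mathrm{Kl}).$$
Up to a shift, $\mathrm{Kl}$ is the Fourier transform of the constant sheaf on the closed orbit $\prod u_i^{n_i}=1$ in $V^*$. Hence $\pi_!$ may be replaced by $\pi_*$ [KL]. On the open set $j:V^\circ\to V$ where all $a_i\ne0$, we have $\mathrm{Kl}=\mathcal V\otimes\omega[r]$ for a nonzero local system $\mathcal V$ [Ka, 4.1.1].

**4.1.2. The open stratum.** For $x\in\mathfrak i^+$ we have $\operatorname{val}\mathfrak D(x)\ge r$, with equality exactly when $x$ maps to $V^\circ$. This is Kostant's criterion for a cyclic element to be regular semisimple [Ko], applied to the leading term of $x$. The affine Springer fibers of such elements are finite.

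By Propositions 1.2.3 and 2.2.3, the restriction of $\mathcal F$ to $\mathcal X_{\le r}$ is therefore nonzero and perverse. So no nontrivial shift of $\mathcal F|_{\mathcal X_\bullet}$ is perverse.

We write $\Gamma=i_*i^!$ both for the complement of $\mathcal X_{\le r}$ and for the complement of $V^\circ$. By base change, $\Gamma\Phi=\Phi\Gamma$.

**4.1.3. Notation.** Let $\mathcal T$ be the class of objects of $\mathcal D_c([V/T])$ which are pulled back along a projection $V\to V_J$ with $J\ne\Delta$. Let $\mathcal C_0$ be the thick subcategory generated by $\Phi(\mathcal T)$. It contains $\mathcal S_{\rm tn}$.

**Lemma 4.1.4.** *(a) For $K,K'\in\mathcal C_0$ we have*
$$\operatorname{RHom}(K,K')=\operatorname{RHom}(\Gamma K,K')=\operatorname{RHom}(\Gamma K,\Gamma K').$$

*(b) There exists $K\in\mathcal C_0$ with $\Gamma K\simeq\Gamma\mathcal F$.*

*(c) Every $K\in\mathcal C_0$ is a sum $K_1\oplus K_2$, where $K_1$ lies in the thick subcategory generated by $\mathcal S_{\rm tn}$, and $K_2$ is orthogonal to $\mathcal S_{\rm tn}$ on both sides.*

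*Proof.* (a) We must show that $\operatorname{RHom}(\Phi(j_*j^*A),\Phi(A'))=0$ for $A,A'\in\mathcal T$. We show that every piece in Lemma 2.4.1 vanishes, and this can be checked after forgetting equivariance. Then $j_*j^*A$ is an iterated extension of shifts of external products $\boxtimes_i\,j_*\mathcal K_i$, where the $\mathcal K_i$ are Kummer sheaves on $\mathbb G_m$, possibly trivial.

Suppose that $A'$ comes from $V_J$. Choose a point $z$ of the closed fundamental alcove at which the simple roots that vanish are exactly those in $J$. Given $w$, there is an $i$ with $\alpha_i(wz)>0$. Then $w^{-1}\alpha_i$ is positive and does not belong to $J$.

The root space of $\alpha_i$ therefore gives a direct factor $\mathbb A^1$ of $E_w$. Along this factor $\operatorname{pr}_2^!A'$ is constant, while the first argument contributes $j_*\mathcal K_i$. Since $R\Gamma_c(\mathbb A^1,j_*\mathcal K_i)=0$, the piece vanishes by the Künneth formula.

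(b) The $T$-orbits in $V\smallsetminus V^\circ$ are the open orbits $O_J\subset V_J$ for $J\ne\Delta$. Take an equivariant local system on $O_J$, extend it to $V_J$ by the $*$-direct image, and pull it back to $V$. We obtain an object of $\mathcal T$ with the prescribed $!$-restriction to $O_J$, whose $!$-restriction to $O_{J'}$ vanishes unless $J'\supset J$.

By descending induction on $J$, the objects $\Gamma(\mathcal T)$ generate all complexes supported on $V\smallsetminus V^\circ$. In particular they generate $\Gamma\mathrm{Kl}$. By (a), the essential image $\Gamma(\mathcal C_0)$ is thick, so it contains $\Gamma\mathcal F$.

(c) The objects admitting such a decomposition form a thick subcategory. If $A$ comes from $V_J$, then $\Phi(A)$ is induced from a complex on the nilpotent cone of $\mathfrak l$, for the parahoric $P$ of type $J$. So it suffices to treat $\operatorname{Ind}_PB$, with $B$ a simple perverse sheaf on that cone.

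If $B$ is a summand of the Springer sheaf $\mathrm{Spr}$ of $L$, then $\operatorname{Ind}_PB$ is a summand of $\operatorname{Ind}_P\mathrm{Spr}=\mathcal S_{\rm tn}$. Otherwise
$$\operatorname{RHom}(B,\mathrm{Spr})=\operatorname{RHom}(\mathrm{Spr},B)=0,$$
by the block decomposition of the equivariant derived category of the nilpotent cone [RR]. The image of $\mathfrak p\cap w\mathfrak i^+$ in $\mathfrak l$ is the nilradical of a Borel subalgebra. Hence, in either direction, the pieces of Lemma 2.4.1 for $\operatorname{Av}_{\mathfrak p}B$ and $\mathcal S_{\rm tn}$ are shifts of these vanishing complexes. Finally, $\operatorname{Ind}_PB$ is a summand of $\operatorname{Av}_{\mathfrak p}B$. ∎

Put $\mathcal A=\operatorname{REnd}(\mathcal S_{\rm tn})$, and consider the $\mathcal A$-module $N=\operatorname{RHom}(\Gamma\mathcal F,\mathcal S_{\rm tn})$.

**Lemma 4.1.5.** *The cohomology of $N$ is concentrated in degree zero, where it is the permutation representation $\overline{\mathbb Q}_\ell[\widetilde W/W_a]$.*

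*Proof.* Let $P$ be a standard parahoric, $z$ a point of its facet, and $\mathfrak p^+$ the pro-nilpotent radical of $\mathfrak p$. Apply Lemma 2.4.1 to $\operatorname{RHom}(\Gamma\mathcal F,\operatorname{Av}_{\mathfrak p^+}\omega)$, with $E=V$ and $E'=0$. Then
$$E_w=V_J,\qquad J=\{i\mid\alpha_i(wz)>0\}\ne\emptyset.$$
Moreover, $J=\Delta$ exactly when $P=I$ and $w\in\Omega$.

Suppose that $J\ne\Delta$, and put $J'=\Delta\smallsetminus J$. Some cocharacter of $T$ has negative weights on $V_J$ and positive weights on $V_{J'}$. Braden's hyperbolic localization theorem [Br] gives the first equality below, and the description of $\mathrm{Kl}$ by $\pi_*$ gives the second, up to a shift:
$$R\Gamma_c\big(V_J,(\Gamma\mathrm{Kl})|^*\big)=R\Gamma\big(V_{J'},\mathrm{Kl}|^!\big)=R\Gamma(T)\otimes R\Gamma(V_{J'},\mathrm{AS})=0.$$
Thus the piece indexed by $w$ vanishes.

Suppose that $J=\Delta$, so that $n_w=0$. Every proper coordinate subspace is contracted to $0$ by a cocharacter. By Mayer–Vietoris, $R\Gamma_c(V,\Gamma\mathrm{Kl})$ is therefore the $!$-fiber of $\mathrm{Kl}$ at $0$. As a complex on $BT$, this fiber is $\pi_{0*}\overline{\mathbb Q}_\ell=\pi_{0!}\overline{\mathbb Q}_\ell[r]$, where $\pi_0:\mathrm{pt}\to BT$. Its contribution to $N$ is $\overline{\mathbb Q}_\ell$ in degree zero.

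So $N$ is a sum of lines indexed by the components of $\mathcal LG/I$, and $\Omega$ permutes them simply transitively. Let $s$ be a simple affine reflection, and $P_s$ the corresponding minimal parahoric. By 3.2.1 and rank one Springer theory, the summand of $\mathcal S_{\rm tn}$ on which $s=-1$ is $\operatorname{Ind}_{P_s}(\delta_0)$. It is a summand of a shift of $\operatorname{Av}_{\mathfrak p_s^+}\omega$, for which all the pieces vanish. Hence $s$ acts trivially on $H^0(N)$. ∎

**Proposition 4.1.6.** *If $\gamma\in\mathcal L\mathfrak g(k)$ and $\operatorname{val}\mathfrak D(\gamma)>r$, then $\operatorname{RHom}_{\mathcal A}(N,\gamma^!\mathcal S_{\rm tn})$ is a direct summand of $\gamma^!\mathcal F$.*

*Proof.* Choose $K=K_1\oplus K_2$ as in Lemma 4.1.4(b),(c). Then $\gamma^!\mathcal F=\gamma^!K$, and part (a) gives $\operatorname{RHom}(K_1,\mathcal S_{\rm tn})=N$. The evaluation map
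$$\gamma^!K_1\to\operatorname{RHom}_{\mathcal A}\big(\operatorname{RHom}(K_1,\mathcal S_{\rm tn}),\gamma^!\mathcal S_{\rm tn}\big)$$
is an isomorphism when $K_1=\mathcal S_{\rm tn}$. Hence it is an isomorphism on the thick subcategory generated by $\mathcal S_{\rm tn}$. ∎

### 4.2. A stratum in type $E_6$

From now on $G$ has type $E_6$.

**4.2.1. The cylinder $Z$.** Halving the Dynkin grading of the nilpotent orbit $E_6(a_3)$ gives a grading $\mathfrak g=\bigoplus_{|i|\le5}\mathfrak g(i)$ with $\dim\mathfrak g(0)=12$. This orbit meets $\mathfrak g(>0)$ in a dense open subset. A generic element of $\mathfrak g(1)\oplus\mathfrak g(-5)$ is regular semisimple ([Sp, §9], [RLYG]).

Let $P$ be the parahoric with $\mathfrak p^+=\mathfrak g(>0)\oplus t\mathfrak g[[t]]$. Let $Z\subset\mathfrak p^+$ be the dense open set of elements $\gamma$ such that:

- the reduction $e$ of $\gamma$ modulo $t$ lies in $E_6(a_3)$;
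- the component of $\gamma$ in $\mathfrak g(1)\oplus t\mathfrak g(-5)$ is regular semisimple at $t=1$.

Proposition 1.2.3, with $S=\{0\}$, gives
$$\sigma(Z)\le2\dim Z+12. \tag{4.1}$$

Over $k((t^{1/6}))$, an element $\gamma\in Z$ is conjugate to $t^{1/6}(\gamma_0+\text{higher terms})$ with $\gamma_0$ regular semisimple. So all its root valuations equal $1/6$, and $\operatorname{val}\mathfrak D(\gamma)=12$.

Its centralizer corresponds to a regular element of order $6$ in $W$. This element is elliptic, since no exponent of $E_6$ is divisible by $6$. Hence the affine Springer fiber $\mathrm{Fl}_\gamma$ is projective, and it has dimension $(12-6)/2=3$ by [Be].

**4.2.2. The module $H$.** Fix $\gamma\in Z(k)$. Consider the finite-dimensional graded $\mathbb H$-module
$$H=H^*(\gamma^!\mathcal S_{\rm tn}),\qquad H^n=H_{-n-6}(\mathrm{Fl}_\gamma).$$
Its lowest degree is $-12$. Let $H_{\rm u}\subset H$ be the summand on which $Q^\vee$ acts unipotently, and let $\mathfrak h$ be the reflection representation of $W$.

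We use two facts from the standard tables ([Ca, §13], [Fr]).

(i) The orbits whose Springer fibers have dimension at most $3$ are $E_6$, $E_6(a_1)$, $D_5$ and $E_6(a_3)$. Their Springer representations are
$$\phi_{1,0}=1,\quad\phi_{6,1}=\mathfrak h,\quad\phi_{20,2}=S^2\mathfrak h-1,\quad\phi_{30,3}=S^3\mathfrak h-\mathfrak h-\phi_{20,2},\quad\phi_{15,5}=\wedge^2\mathfrak h.$$
The last two belong to $E_6(a_3)$, whose Springer fiber has dimension $3$.

(ii) We have $\mathfrak h\otimes\wedge^2\mathfrak h=\mathfrak h\oplus\phi_{20,10}\oplus\phi_{64,4}$, where $\phi_{20,10}=\wedge^3\mathfrak h$.

**Lemma 4.2.3.** *Only the five representations in* (i) *occur in $H$. Moreover, $\wedge^2\mathfrak h$ occurs in $H_{\rm u}^{-12}$.*

*Proof.* The fibers of $\mathrm{Fl}_\gamma\to\mathcal LG/\mathcal L^+G$ are Springer fibers of dimension at most $3$. By 3.2.1, the action of $W$ on $H$ comes from the classical Springer sheaf. Every other isotypic summand of that sheaf vanishes at all the reductions of $\gamma$. This proves the first assertion.

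The Springer fiber $\mathcal B_e\subset\mathrm{Fl}_\gamma$ has dimension $3$. So $H_6(\mathcal B_e)$ embeds in $H^{-12}$, and it contains $\wedge^2\mathfrak h$.

It remains to show that $\wedge^2\mathfrak h$ does not occur in $H'=H/H_{\rm u}$. Take $w_1,w_2,w_3\in W$ in the classes $E_6$, $E_6(a_1)$, $E_6(a_2)$. The formulas in (i) give the following character values, where $\Phi_d$ denotes a cyclotomic polynomial.

| | characteristic polynomial | $\phi_{1,0}$ | $\phi_{6,1}$ | $\phi_{20,2}$ | $\phi_{30,3}$ | $\phi_{15,5}$ |
|---|---|---|---|---|---|---|
| $w_1$ | $\Phi_3\Phi_{12}$ | $1$ | $-1$ | $0$ | $1$ | $0$ |
| $w_2$ | $\Phi_9$ | $1$ | $0$ | $-1$ | $0$ | $0$ |
| $w_3$ | $\Phi_3\Phi_6^2$ | $1$ | $1$ | $-2$ | $-1$ | $2$ |

Thus the trace of $w_1-2w_2+w_3$ on $H'$ is twice the multiplicity of $\wedge^2\mathfrak h$.

Now $\det(1-w_i)=3=[X_*(T):Q^\vee]$, so $(1-w_i)X_*(T)=Q^\vee$. A character of $X_*(T)$ fixed by $w_i$ is therefore trivial on $Q^\vee$. Hence $w_i$ permutes the generalized $X_*(T)$-eigenspaces of $H'$ without fixing any, and its trace on $H'$ is zero. ∎

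Write $E^{a,b}$ for the part of internal degree $b$ in $\operatorname{Ext}^a_{\mathbb H}(H^0(N),H)$.

**Lemma 4.2.4.** *We have $E^{a,b}\ne0$ for some $a,b$ with $a+b<-12$.*

*Proof.* Fix an orthonormal basis of $\mathfrak h$. The logarithm of the action of $Q^\vee$ gives operators $x_1,\dots,x_6$ of degree $0$ on $H_{\rm u}$. The action of $H^2(BT)$ gives operators $y_1,\dots,y_6$ of degree $2$. By Theorem B, all these operators commute, and each family transforms under $W$ as $\mathfrak h$.

By Lemma 4.1.5 and Frobenius reciprocity, our Ext groups are computed by the Koszul complex
$$\operatorname{Hom}_W\big(\wedge^\bullet(\mathfrak h_x\oplus\mathfrak h_y),H_{\rm u}\big).$$
Here $\mathfrak h_x$ and $\mathfrak h_y$ are copies of $\mathfrak h$ of internal degrees $0$ and $2$. Cochains of exterior degree $a$ have internal degree at least $-12-2a$. So a nonzero cocycle in $\operatorname{Hom}_W(\wedge^a\mathfrak h_y,H_{\rm u}^{-12})$ cannot be a coboundary, and its total degree is $-12-a$. It suffices to find such a cocycle with $a=1$ or $a=2$.

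By Lemma 4.2.3 there is a nonzero $W$-map $u:\wedge^2\mathfrak h\to H_{\rm u}^{-12}$. Denote its components by $u_{jl}$. By the same lemma and (ii), every $W$-map $\mathfrak h\otimes\wedge^2\mathfrak h\to H$ factors through the contraction to $\mathfrak h$. Hence there are $W$-maps $v,v':\mathfrak h\to H_{\rm u}$ such that
$$x_iu_{jl}=\delta_{ij}v_l-\delta_{il}v_j,\qquad y_iu_{jl}=\delta_{ij}v'_l-\delta_{il}v'_j. \tag{4.2}$$

Suppose that $v=0$. Then every $x_i$ kills $u$, and $y_iu_{jl}=0$ for distinct $i,j,l$. So $u$, viewed as a map on $\wedge^2\mathfrak h_y$, is a cocycle.

Suppose that $v\ne0$. Given $i\ne l$, choose $j\ne i,l$. Then $v_l=x_ju_{jl}$, and (4.2) gives
$$x_iv_l=x_jx_iu_{jl}=0,\qquad y_iv_l=x_jy_iu_{jl}=0.$$
Also $x_lv_l=x_jx_lu_{jl}=-x_jv_j$ whenever $j\ne l$. Using three distinct indices, we conclude that $x_lv_l=0$. Thus
$$x_iv_l=0,\qquad y_iv_l-y_lv_i=0\qquad\text{for all }i,l.$$
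These equations say that $v$, viewed as a map on $\mathfrak h_y$, is a cocycle. ∎

### 4.3. Proof of Theorem C

By 4.1.2 and Proposition 2.3.2, it suffices to show that $\mathcal F$ violates (2.2) on the cylinder $Z$ of 4.2.1. Assume the contrary.

Since $Z$ lies over an elliptic stratum, the reduced family of affine Springer fibers over it is fp-proper [BKV, 4.3.3]. Hence $f_Z^!\mathcal F$ is constructible, and its cohomology sheaves are lisse on a dense open subcylinder. Choose $\gamma$ in this subcylinder with polynomial entries, so that $\gamma$ is defined over a finite field. By (2.2) and (4.1),
$$H^n(\gamma^!\mathcal F)=0\quad\text{for }n<-12. \tag{4.3}$$

Consider the spectral sequence
$$E_2^{a,b}=E^{a,b}\ \Longrightarrow\ H^{a+b}\operatorname{RHom}_{\mathcal A}(N,\gamma^!\mathcal S_{\rm tn}).$$
It has finitely many columns, and a power of Frobenius acts on it. The algebra $\mathbb H$ is pure. On $H^0(N)$, Frobenius preserves the lines of Lemma 4.1.5 and commutes with $\Omega$, so it acts by a scalar.

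The element $\gamma$ is equivalued, so the homology of $\mathrm{Fl}_\gamma$ is pure by the main theorem of [GKM]. Thus $E_2^{a,b}$ is pure of weight $b$ plus a fixed constant. Every differential changes $b$, so the spectral sequence degenerates.

By Lemma 4.2.4, the abutment is nonzero in some degree less than $-12$. By Proposition 4.1.6, so is the cohomology of $\gamma^!\mathcal F$. This contradicts (4.3). ∎
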